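# The radial vortex is the only solution of the Ginzburg–Landau equation in the disc

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every $\varepsilon>0$, the Ginzburg–Landau equation in the unit disc with boundary value $x$ has exactly one solution, the radial vortex. No minimality, stability or symmetry is assumed. This answers Problem 10 of Bethuel, Brezis and Hélein, which is Open Problem 2.1 in Brezis's list. The proof uses a Pohozaev identity centred at a zero of the solution and tilted by an affine weight.

## 1. Introduction

Let $B$ be the unit ball of $\mathbb R^N$ and write $\lambda=R^2=\varepsilon^{-2}$. Consider weak solutions $u\in H^1\cap L^4(B;\mathbb R^N)$ of

$$-\Delta u=\lambda(1-|u|^2)u\ \text{ in }B,\qquad u(x)=x\ \text{ on }\partial B. \tag{1}$$

They are smooth on $\overline B$ and satisfy $|u|\le1$. One of them is the radial vortex $U=f(|x|)\,x/|x|$. Bethuel, Brezis and Hélein [1, Problem 10] asked whether it is the only one when $N=2$. Brezis restated the question as Open Problem 2.1 in [2].

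**Known results for minimizers.** The vortex $U$ is the unique energy minimizer for every $\varepsilon$. This was proved by Ignat, Nguyen, Slastikov and Zarnescu [7] for $N\ge7$, by Chen, Liu, Wei and Yang [3] for $N=2$ (Brezis's weaker Open Problem 2.2), and by Ignat and Nguyen [5] for all $N\ge2$. These results do not exclude other solutions.

**Known results for arbitrary solutions in the disc.** Uniqueness holds by convexity for $\varepsilon\ge\lambda_1^{-1/2}$, where $\lambda_1$ is the first Dirichlet eigenvalue. Ji and Sheng [8] extended this to $\varepsilon>\lambda_1^{-1/2}-\delta$, with $\delta>0$ obtained by compactness. Pacard and Rivière [10, Theorem 10.2] proved uniqueness for sufficiently small $\varepsilon$.

We settle the whole range.

**Theorem 1.** *Let $N=2$. For every $\varepsilon>0$, $U$ is the only solution of (1).*

The proof does not use the results above. In Section 6 we add a short argument that extends the theorem of [7], for the standard potential, from minimizers to all solutions.

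**Theorem 2.** *The same conclusion holds for $N\ge7$.*

We do not treat $3\le N\le6$.

**Method.** Our starting point is Mironescu's idea [9], also used in [10], of dividing $u$ by the radial profile and applying a Pohozaev identity. It gives $u=U$ provided that $u(0)=0$. The difficulty is to locate the zero.

We centre the identity at an arbitrary zero, at distance $a$ from the origin, and weight it by $1+tx_1$. The weight produces a gain of order $ta$. An explicit multiplier and the profile of the entire vortex together give $a<0.6\,\varepsilon$. The profile of a slightly larger disc then gives $a=0$.

All decimals below are exact rational numbers, and the numerical inequalities can be checked by hand. Until Section 6, $N=2$.

## 2. Radial profiles

For functions of a radial variable $r$, write $\dot g=rg'(r)$ and $X=\lambda r^2$. For $r_0\in(0,\infty]$, the *profile of radius $r_0$* is the solution of

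$$\ddot f-f+Xf(1-f^2)=0,\qquad f(0)=0,\quad f(r_0)=1,$$

with $0<f<1$ and $f'>0$ on $(0,r_0)$. It exists and is unique, and $f=f'(0)\,r\,(1-X/8+\cdots)$ is a power series near $0$ with $f'(0)>0$; see [4, 6]. Set

$$p=\dot f/f,\quad \eta=1-f^2,\quad q=X\eta,\quad m=f^{-2},\quad \tilde m=m-1,\quad \ell=\tfrac12Xm\eta^2 .$$

Then

$$\dot p=1-p^2-q,\qquad \dot q=2q-2Xpf^2. \tag{2}$$

If $r_0<\infty$, put $\alpha=p(r_0)$ and $J(r)=\int_r^{r_0}X\eta^2\,dr/r$. By (2), $\big(f^2(1-p^2)+\frac12X\eta^2\big)^{\textstyle\cdot}=X\eta^2$. Hence

$$p^2=m(\alpha^2+J)-\tilde m+\ell. \tag{3}$$

These identities persist when $f$ is continued beyond $r_0$.

**Lemma 3.** *On $(0,r_0]$ the following hold.*

(a) $X\tilde m\le1+\dfrac{12}{X+4}$.

(b) *$p<1$, and $Xp^2\le8/3$ wherever $X\ge4$.*

(c) *$\eta\le p$ and $q\le2(1-p^2)$. Consequently $|\dot p|\le1-p^2$, $-\dot p\le q/2$ and $m|\dot p|\le1+p$.*

(d) *If $r_0=\infty$, then $p$ is decreasing. If $r_0<\infty$, then $p$ decreases to a minimum $\mu$ at some $r_*<r_0$ and increases afterwards, also beyond $r_0$. Moreover $2\alpha^2\le\mu(1+\mu)$.*

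For $r_0=\infty$, the inequalities $\eta\le p<1$ and $\dot p<0$ also appear in [5].

*Proof.* (a) Let $M=X+1+12/(X+4)$, $f_0=(X/M)^{1/2}$ and $v=4/(X+4)$. A computation gives

$$\ddot f_0-f_0+Xf_0(1-f_0^2)=\frac{Xf_0}{M^2}\Big[9(1-2v)^2+v^2\big(3-\tfrac94v(1-v)\big)\Big]>0 .$$

Thus $(f\dot f_0-f_0\dot f)^{\textstyle\cdot}>Xff_0(f_0^2-f^2)$. On a maximal interval where $f_0>f$, this Wronskian starts nonnegative, so $f_0/f$ increases. The interval therefore reaches $r_0$, where the limit of $f_0/f$ is at most $1$. This is a contradiction. So $f_0\le f$, which is (a).

(b) Put $w=1-q/4\le1$. By (2),

$$\big(X(w-p)\big)^{\textstyle\cdot}=X\big[(1-p)^2+\tfrac12Xpf^2\big]>0,$$

so $p<w$. For $X\ge2.1$ let $g=\min\{(2.1/X)^{1/4},(8/(3X))^{1/2}\}$. The two branches meet at $X=3.38\ldots$, where $g=0.887\ldots$. It suffices to show that $p<gw$. This holds at $X=2.1$. At a first point of equality, the left derivative of $p-gw$ is

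$$(p-gw)^{\textstyle\cdot}=-3g^2w^2+Kw-(3-2g),\qquad K=4-2g+2g^2-\dot g-\tfrac12g^2X .$$

We show that this is negative, which is a contradiction. It is negative for every $w>0$ if $K<2g\sqrt{9-6g}$, and the right side of this condition is concave in $g$.

On the first branch, $K\le2.95-1.5g+2g^2$. This convex bound satisfies the condition at $g=0.88$ and $g=1$, hence in between.

On the second branch, $K=\frac83-g+2g^2$. The condition holds at $g=0.7$ and $g=0.89$, hence in between. If $g\le0.7$, then $K\ge6g^2$, so the quadratic is increasing for $w\le1$. Its value at $w=1$ is $-(g^2-g+\frac13)<0$.

(c) Let $G=X\tilde m$ and $H=1+3\eta-G$. We have $\dot G=-2Xm(p-\eta)$, and $(p-\eta)^{\textstyle\cdot}=f^2H$ wherever $p=\eta$. Near $0$, $p-\eta=X(1/G(0)-1/4)+O(X^2)$.

Suppose that $p<\eta$ on some maximal interval. Then $H\le0$ at its left end, even if that end is $0$. On the interval, $G$ increases and $H$ strictly decreases, so $p-\eta$ cannot return to zero. Thus $G$ exceeds $1$ and increases up to $r_0$. This contradicts $G(r_0)=0$ if $r_0<\infty$, and (a) if $r_0=\infty$. Hence $\eta\le p$, that is, $m\le1/(1-p)$.

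The bound on $q$ follows from $\big(f^2(2-2p^2-q)\big)^{\textstyle\cdot}=2Xf^2(p-\eta)\ge0$. The remaining bounds follow from (2).

(d) We have $(f^2\dot p)^{\textstyle\cdot}=2Xf^2(pf^2-\eta)$, and $\dot p<0$ near $0$. At a first zero $r_*$ of $\dot p$ we must have $pf^2\ge\eta$. The function $pf^2-\eta$ has positive derivative wherever $\dot p\ge0$, so $\dot p>0$ after $r_*$. If $r_0=\infty$, this is impossible because $f$ is bounded. If $r_0<\infty$, then $r_*$ exists because $\dot p(r_0)=1-\alpha^2>0$.

At $r_*$ we have $q=1-\mu^2$ and $\eta\le\mu/(1+\mu)$. So (3) gives $\alpha^2\le\mu^2+\frac12\eta(1-\mu^2)\le\frac12\mu(1+\mu)$. ∎

**Proposition 4.** *Theorem 1 holds for $R\le2.6$.*

*Proof.* Let $v=u-U$ and $\rho=|x|^2$. Since $p<1$, we have $|U|^2\ge\rho$. Therefore

$$(|u|^2u-|U|^2U)\cdot v=|U|^2|v|^2+\big(|v|^2+\tfrac32U\cdot v\big)^2-\tfrac14(U\cdot v)^2\ge\tfrac34\rho|v|^2 .$$

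Testing the difference of the two equations with $v$ gives $\int|\nabla v|^2\le\int(6.76-5.07\rho)|v|^2$.

The positive function $\chi=(1-\rho)\exp(-0.69\rho+0.095\rho^2)$ satisfies

$$-\Delta\chi/\chi=6.76-\rho\big[3.04+(1.38-0.38\rho)^2\big]\ge6.76-4.95\rho .$$

By Picone's inequality, $\int|\nabla v|^2\ge\int(6.76-4.95\rho)|v|^2$. Hence $v=0$. ∎

From now on $R\ge2.6$.

## 3. The tilted Pohozaev inequality

A solution $u$ of (1) has a zero, by degree theory. After rotating the domain and the target together, we may assume that $u(ae_1)=0$ with $0\le a<1$.

Let $(r,\vartheta)$ be polar coordinates **centred at $ae_1$**, and let $y=x-ae_1$. Let

$$n=1+tx_1=1+ta+tr\cos\vartheta,$$

where either $0<t\le1$ or $t=a=0$.

On $\partial B$ write $x=\nu=(c,s)=(\cos\theta,\sin\theta)$. There

$$r^2=1+a^2-2ac,\qquad j:=y\cdot\nu=1-ac,$$

so functions of $r$ become functions of $c$. We write $\langle\cdot\rangle=\frac1{2\pi}\int_0^{2\pi}\cdot\;d\theta$, and $\langle\cdot\rangle_\pm$ for the part of this integral where $\pm c>0$.

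The series $(1-a^2)/r^2=1+2\sum a^k\cos k\theta$ and $s/r^2=\sum a^{k-1}\sin k\theta$, together with $2j=r^2+1-a^2$, give

$$\Big\langle\frac{nj}{r^2}\Big\rangle=1+\frac{ta}2,\qquad\Big\langle\frac{s^2}{r^2}\Big\rangle=\frac12,\qquad\Big\langle\frac{s^2}{r^4}\Big\rangle=\frac1{2(1-a^2)}. \tag{4}$$

For $t=1$ they also give

$$\Big\langle\frac n{r^2}\Big\rangle=2\Big\langle\frac{ns^2}{r^4}\Big\rangle=\frac1{1-a},\quad\Big\langle\frac n{r^4}\Big\rangle=\frac1{(1-a)^3(1+a)},\quad\Big\langle\frac{nj}{r^4}\Big\rangle=\frac{2-a}{2(1-a)^2}. \tag{5}$$

A *multiplier* is a collection of smooth functions $m>0$, $p$, $\eta$, $\Gamma$ on $(0,1+a]$, not necessarily coming from a profile, such that $h:=-\dot m/2>0$ and

$$2X(m+h)\eta=2Xh-\ddot h-4(hp)^{\textstyle\cdot}-4hp^2,\qquad\dot\Gamma=-X(m+h)\eta^2-4hp^2 . \tag{6}$$

We also require that, for some $\kappa>0$, as $r\to0$,

$$r^2m\to\kappa,\quad r^2h\to\kappa,\quad r^2\dot h\to-2\kappa,\quad p\to1,\quad\Gamma-\dot h-4hp\to\lambda\kappa/2. \tag{7}$$

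Put $E=\dot h+2hp$ and $m_-=m|_{r=1+a}$. On $\partial B$ define

$$d(c)=\int_{-1}^c n\,\partial_cm\;dc .$$

Both $n$ and $m$ are nondecreasing in $c$, so

$$0\le d\le n(m-m_-),\qquad nm-acd\ge nm\min(1,j). \tag{8}$$

**Proposition 5.** *Take a multiplier and a continuous function $\Omega(r)$ that equals $\Gamma-2E\eta$ near $r=0$. Then $\mathcal G\le\mathcal I$, where*

$$\mathcal G=\Big\langle nj\Big(\frac\Gamma{r^2}-m\Big)+tas^2\Big(\frac\Omega{r^2}-m\Big)-\frac{n^2h^2+a^2d^2s^2}{nm-acd}\Big\rangle,$$

$$\mathcal I=\frac1{2\pi}\int_B\Big[\frac{t^2E^2\cos^2\vartheta}{\lambda n(m+h)}+tr\cos\vartheta\,(\Gamma-2E\eta-\Omega)\Big]\frac{dr}r\,d\vartheta .$$

*If $t=a=0$ and $\mathcal G=0$, then $r\,\partial_ru=pu$.*

*Proof.* Let $\sigma=1-|u|^2$. The stress tensor

$$T_{ik}=\partial_iu\cdot\partial_ku-\delta_{ik}\big(\tfrac12|\nabla u|^2+\tfrac14\lambda\sigma^2\big)$$

is symmetric and divergence free. Choose $L(r)$ and $\Theta(r)$ with $L'=-rm$ and $\Theta'=-\Omega/r$. Normalize $L$ by $tL=anm$ at $x=-e_1$. Define

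$$Z=nmy+tLe_1,\qquad W=2TZ+nh\nabla\sigma-\sigma\nabla(nh)+n(\Gamma-4hp\sigma)\frac y{r^2}+t\Theta e_1 .$$

*The divergence.* The derivatives of $n$ and $L$ contribute an antisymmetric matrix to $\nabla Z$. Hence $\operatorname{div}(TZ)=n(m\operatorname{tr}T-2hT_{rr})$. Since $2|\nabla u|^2=-\Delta\sigma+2\lambda\sigma(1-\sigma)$, this gives

$$\operatorname{div}(2TZ)=n\big[-\lambda(m+h)\sigma^2-4h|u_r|^2-h\Delta\sigma+2\lambda h\sigma\big].$$

We also have

$$|u_r-pu/r|^2=|u_r|^2+p\sigma_r/r+p^2(1-\sigma)/r^2,$$

$$r^2\Delta(nh)=n\ddot h+2tr\dot h\cos\vartheta,\qquad r^2\operatorname{div}(ng\,y/r^2)=n\dot g+trg\cos\vartheta$$

for any radial function $g$. Combining these with (6), we obtain

$$\operatorname{div}W=-4nh\Big|u_r-\frac pru\Big|^2-\lambda n(m+h)(\sigma-\eta)^2+\frac{t\cos\vartheta}r(\Gamma-\Omega-2E\sigma). \tag{9}$$

Completing the square in $\sigma-\eta$ shows that $r^2\operatorname{div}W$ is at most the bracket in $\mathcal I$.

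*The flux at the zero.* Consider the flux of $W$ through a small circle about $ae_1$, divided by $2\pi$. The term $2TZ$ contributes $-(1+ta)\lambda\kappa/2+o(1)$, because $\operatorname{tr}T=-\lambda/2$ at the zero. The terms independent of $u$ contribute exactly $(1+ta)(\Gamma-\dot h-4hp)$. What remains is the mean of

$$-nhr\,\partial_r|u|^2+|u|^2\big(r\,\partial_r(nh)+4nhp\big).$$

This tends to $0$ by (7), since $|u|^2=O(r^2)$ and $r\,\partial_r|u|^2=2|u|^2+O(r^3)$. By (7) again, the total flux tends to $0$.

*The flux through $\partial B$.* On $\partial B$ we have $\partial_cL=am$, so $Z=nm\nu-ad\,e_1$. Its normal and tangential components are $Z_\nu=nm-acd$ and $ads$. Since $\sigma=0$ and $u=\nu$ there,

$$W\cdot\nu=Z_\nu(|u_\nu|^2-1)+2u_\nu\cdot(ads\,\nu^\perp-nh\,\nu)+nj\Gamma/r^2+t\Theta c .$$

The terms containing $u_\nu$ sum to at least $-(n^2h^2+a^2d^2s^2)/Z_\nu$. Integration by parts gives $\langle cg\rangle=\langle s^2\partial_cg\rangle$. Hence

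$$\langle\Theta c\rangle=a\langle s^2\Omega/r^2\rangle,\qquad\langle Z_\nu\rangle=\langle nmj+tLc\rangle=\langle nmj+tas^2m\rangle .$$

So $\langle W\cdot\nu\rangle\ge\mathcal G$. Both assertions now follow from (9) and the divergence theorem. ∎

To estimate $\mathcal I$ we use

$$\frac1{2\pi}\int_0^{2\pi}\frac{\cos^2\vartheta}n\,d\vartheta=\frac1{1+ta}\,\varphi\Big(\frac{tr}{1+ta}\Big),\qquad\varphi(\rho)=\frac{(1-\rho^2)^{-1/2}-1}{\rho^2}. \tag{10}$$

The function $\varphi$ is increasing and convex in $\rho^2$, with $\varphi(0)=\frac12$ and $\varphi(\frac34)<0.91$. Also $\int_0^1(\varphi-\frac12)\,d\rho/\rho=\frac14+\frac12\log2<0.6$. Therefore, if $t=1$ and $\Omega=\Gamma-2E\eta$ everywhere,

$$\mathcal I\le\frac1{\lambda(1+a)}\Big[\frac12\int_0^{1+a}\frac{E^2}{m+h}\frac{dr}r+0.6\sup\frac{E^2}{m+h}\Big]. \tag{11}$$

**Profiles give multipliers.** Take $m,p,\eta$ from a profile defined on $(0,1+a]$, and set $\Gamma=m+mp^2-\ell$. Then $h=mp$ and $E=m\dot p$. The equations (6) follow from (2). The last limit in (7) follows from $\Gamma-\dot h-4hp=X\tilde m(1-\eta/2)$. By (6), $\Gamma$ is decreasing. By Lemma 3(c),

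$$\frac{E^2}{m+h}=\frac{m\dot p^2}{1+p}\le|\dot p|\quad\text{for }r\le r_0. \tag{12}$$

For these multipliers the boundary term becomes

$$\mathcal G=\Big\langle n\Big[acm-\ell+\Big(\frac j{r^2}-1\Big)\Gamma\Big]+tas^2\Big(\frac\Omega{r^2}-m\Big)-\mathcal R\Big\rangle,\qquad\mathcal R=\frac{acd\,nmp^2+a^2d^2s^2}{nm-acd}. \tag{13}$$

We shall also use

$$\frac j{r^2}-1=\frac{a(c-a)}{r^2}=\frac{ac}j-\frac{a^2s^2}{jr^2}. \tag{14}$$

## 4. Every zero is close to the centre

In this section $t=1$ and $\Omega=\Gamma-2E\eta$.

**Lemma 6.** $a<\max\{1/7,\ 0.6/R\}$.

*Proof.* Suppose not, and let $\kappa=2/\lambda$. Then $\kappa\le0.3$ and $\kappa\le50a^2/9$. Take

$$h=\frac2X=\frac\kappa{r^2},\qquad m=1+h,\qquad p=\frac4{X+4},\qquad\eta=\frac p4(2-p+3p^2),$$

$$\Gamma=2h+\frac{29}{32}-\frac p2-p^2-\frac{p^3}8-\frac{9p^4}{32}.$$

Using $2h=p/(1-p)$ and $\dot p=-2p(1-p)$, one checks (6) and (7). Moreover $E=-p$ and $E^2/(m+h)=p^2(1-p)$. This function has maximum $4/27$, and its integral against $dr/r$ over $(0,\infty)$ is $1/4$. So (11) gives $\mathcal I\le0.107\kappa/(1+a)$.

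Since $h\ge p/2+p^3$,

$$\Omega=2h+\tfrac{29}{32}-\tfrac12p-\tfrac58p^3+\tfrac{39}{32}p^4\ge0.9+h .$$

Also $\Gamma\ge0.9+0.88h$, because $800(1-p)(\Gamma-0.9-0.88h)$ equals

$$p(3p-1)^2(25p^2+77)+p^2(5p-1.8)^2+(58.76p^2-34p+5),$$

and the last quadratic has negative discriminant.

By (8), $d\le nh$. The Cauchy–Schwarz inequality then gives

$$\frac{n^2h^2+a^2d^2s^2}{nm-acd}\le\frac{nh^2}{1+(1-a)h}+na^2s^2h^2\le n\Big[\frac9{16}h^2+\frac h{16(1-a)}+a^2s^2h^2\Big].$$

Inserting (4) and (5), we find

$$\mathcal G-\mathcal I\ge0.9a-0.1+\kappa(P_1-\kappa P_2), \tag{15}$$

where

$$P_1=\frac{0.8175-0.44a}{(1-a)^2}+\frac a{2(1-a^2)}-1-a-\frac{0.107}{1+a},\qquad P_2=\frac9{16(1-a)^3(1+a)}+\frac{a^2}{2(1-a)} .$$

We show that the right side of (15) is positive, contradicting Proposition 5.

*Case $1/7\le a\le1/4$.* Expand the first two terms of $P_1$ in power series and use $1/(1+a)\le1-0.8a$. This gives $P_1\ge-0.29+0.78a+1.57a^2+2.45a^3$. By convexity, $P_2\le0.5625+2.2a$. Since $\kappa\le50a^2/9$,

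$$\frac{\mathcal G-\mathcal I}\kappa\ge\frac{0.162}a-\frac{0.018}{a^2}-0.29+0.78a-1.56a^2-9.8a^3 .$$

The right side is concave on $[1/7,1/4]$ and exceeds $0.01$ at both ends.

*Case $a\ge1/4$.* Since $|\Delta u|\le2\lambda/(3\sqrt3)$, the maximum principle gives $|u(x)-x|\le\lambda(1-|x|^2)/(6\sqrt3)$. At the zero, this says $\kappa\le(1-a^2)/(3\sqrt3\,a)$. Use this bound for $a\ge1/2$, and $\kappa\le0.3$ for $a\le1/2$. In both cases $\kappa\le0.4(1-a^2)$. Hence

$$P_1-\kappa P_2\ge\frac{0.5925-0.44a}{(1-a)^2}-1.0856-\frac a2-0.4a^2\ge-0.4931+0.245a+0.4975a^2>-0.41 .$$

So $\mathcal G-\mathcal I\ge0.125-0.3\cdot0.41>0$. ∎

**Proposition 7.** $aR<0.6$.

*Proof.* By Lemma 6 we may assume that $R\ge4.2$ and $a\le1/7$. Use the profile of radius $\infty$. Lemma 3(a) gives

$$q\le\frac{X(X+16)}{X^2+5X+16}\le1.62 .$$

So $0\le-\dot p\le0.81$. By (11) and (12), $\mathcal I\le0.986/(\lambda(1+a))$.

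On $\partial B$ we have $X\ge12.96$. There Lemma 3 gives

$$q\le1.51,\qquad X\tilde m\le1.708,\qquad\tilde m\le0.132,\qquad p^2\le0.206 .$$

Hence $\ell=q\tilde m/2\le1.29/X$, and so $\langle n\ell\rangle\le1.29/(\lambda(1-a))$. By (8), $d\le n\tilde m$, and

$$\langle\mathcal R\rangle\le\tfrac76\big(0.264\cdot0.206\,a/\pi+0.132^2a^2\big)\le0.025a .$$

The function $\Gamma$ is decreasing, $\Gamma\ge1-\ell$, and $\ell\to0$ at infinity. Thus $\Omega\ge\Gamma\ge1$, and $a\langle s^2\Omega/r^2\rangle\ge a/2$.

By (14), $j/r^2-1$ has the sign of $c-a$, while $\Gamma$ increases with $c$. Hence

$$\langle n(j/r^2-1)\Gamma\rangle\ge\Gamma|_{c=a}\,\langle n(j/r^2-1)\rangle\ge a/2 .$$

Finally, $nc-s^2=\partial_\theta(ns)$, so $\langle(nc-s^2)m\rangle=\langle ns^2\partial_cm\rangle\ge0$.

Now (13) and Proposition 5 give

$$0.975\,a\le\frac1\lambda\Big(\frac{1.29}{1-a}+\frac{0.986}{1+a}\Big)\le\frac{2.37}{R^2}.$$

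Therefore $aR\le2.44/4.2<0.6$. ∎

## 5. Proof of Theorem 1

We now know that $R\ge2.6$ and $A:=aR\le0.6$, so $a\le3/13$. Use the profile of radius $r_0=\sqrt{1+a^2}$, continued to $r=1+a$; Step 1 justifies the continuation. Take

$$t=\tfrac54A\le\tfrac34,\qquad\Omega=\begin{cases}\Gamma-2\tilde m\dot p,&r\le r_0,\\ \Gamma,&r\ge r_0.\end{cases}$$

If $a=0$, then on $\partial B$ we have $m=1$, $h=\alpha$ and $\Gamma=1+\alpha^2$, so $\mathcal G=0$. By Proposition 5, $u/f$ is constant along rays. Hence $u=U$.

It remains to show that $a>0$ implies $\mathcal G>\mathcal I$. Set

$$S=Rr_0,\qquad b=S\alpha,\qquad\varrho=r/r_0,\qquad\xi=|\log\varrho|,\qquad z=\varrho\,|1/f-f| .$$

Then $\ell=S^2z^2/2$. By Lemma 3(b),

$$2.6\alpha\le b\le\min\{1.633,\ 1.027R\alpha\},\qquad\alpha\le0.629. \tag{16}$$

On $\partial B$ we have $\varrho^2=1-2ac/r_0^2$, $\ \varrho\le1.2$ and $X\ge(R-A)^2\ge4$. In particular, $r\le r_0$ exactly when $c\ge0$.

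### Step 1. The profile on $[1-a,1+a]$

**The range $r\le r_0$.** Let $C=\sqrt{8/3}$. Since $p\le C/(S\varrho)$,

$$q\le2X\log(1/f)\le\bar q:=2CS\varrho(1-\varrho).$$

We have $(pf)^{\textstyle\cdot}=f(1-q)$. Both $f$ and $1-\bar q$ increase with $\varrho$, because $\varrho>1/2$. Moreover,

$$\int_\varrho^1\bar q\,\frac{d\varrho}\varrho=CS(1-\varrho)^2\le\tfrac12CS(1-\varrho^2)\,\xi\le CA\,\xi\le\xi .$$

Chebyshev's integral inequality gives $\alpha-pf\ge\int_\varrho^1f(1-\bar q)\,d\varrho/\varrho\ge0$. Thus $p^2\le m\alpha^2$ and $f\ge1-\alpha\xi$.

By convexity in $a$, $\ \xi\le\log(r_0/(1-a))\le1.25a$. Hence $f\ge1-0.79a$, $\ 1/f\le1+0.97a$ and $\varrho f\ge0.6128$. Using $2\varrho\xi\le1-\varrho^2$ and $\tilde m=z/(\varrho f)$, we obtain for $c\ge0$

$$z\le2\alpha ac\,\frac{1+0.485a}{1+a^2}\le2.12\,\alpha ac,\qquad z\le\tilde m\le3.46\,\alpha ac\le0.51c. \tag{17}$$

**The range $r\ge r_0$.** Here $\xi\le0.182$ and $\varrho\xi\le(\varrho^2-1)/2\le a/r_0^2$, so $X\xi^2\le A^2$. Write $\log f=\bar p\,\xi$. By Lemma 3(d), $\bar p$ is increasing and $\alpha\le\bar p\le p$.

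As long as $\log f\le0.16$, we have $\dot p\le1-\alpha^2+2.36X\log f$. Integrating twice gives

$$\bar p\le\alpha+\tfrac12(1-\alpha^2)\xi+0.394A^2\bar p .$$

Thus $\bar p\le0.84$ and $\log f\le0.153$. So $f$ does extend to $r=1+a$, with these bounds.

Since $z=2\varrho\sinh(\bar p\xi)\le\bar p(\varrho^2-1)$, we obtain for $c\le0$

$$\ell\le2a^2c^2Q_A^2,\qquad Q_A=\frac{b+\frac12(1-\alpha^2)A}{1-0.394A^2}. \tag{18}$$

The function $Q_A^2$ is convex in $A$. Hence

$$Q_A^2\le b^2+\tfrac43t\,(Q^2-b^2)\le Q^2,\qquad Q:=\frac{b+0.3(1-\alpha^2)}{0.858}. \tag{19}$$

We also have

$$d_0:=d(0)\le1-m_-\le\min\{0.264,\ 1.68a\}. \tag{20}$$

### Step 2. The boundary term

Let $\hat\Gamma=\Gamma-\Gamma(r_0)=\Gamma-1-\alpha^2$. By (4) and (13),

$$\mathcal G=ta(1+\alpha^2)+\langle\Phi\rangle,$$

$$\Phi=n\Big[ac\tilde m-\ell+\Big(\frac j{r^2}-1\Big)\hat\Gamma\Big]+tas^2\Big[\frac{\Omega-1-\alpha^2}{r^2}-\tilde m\Big]-\mathcal R .$$

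**The half $c\le0$.** Here $ac\tilde m\ge0$ and $(j/r^2-1)\hat\Gamma\ge0$. By (8) and (20),

$$\mathcal R\le a^2s^2(m-m_-)^2/m\le0.07a^2s^2 .$$

Since $X\eta^2$ increases beyond $r_0$, we have $mJ\ge-2\xi\ell\ge-\ell$. So (3) gives

$$mp^2-\alpha^2\ge(1-m)\big(m-(1+m)\alpha^2\big)\ge0,$$

where we used $m\ge0.73$ and $\alpha^2\le0.4$. Therefore

$$\hat\Gamma-r^2\tilde m=\tilde m(1-r^2)+mp^2-\alpha^2-\ell\ge-\ell .$$

We conclude that

$$-\Phi\le2a^2c^2Q_A^2\,(n+tas^2)+0.07a^2s^2\qquad(c\le0). \tag{21}$$

**The half $c\ge0$.** By (3),

$$\hat\Gamma=\tilde m(\alpha^2+p^2)+mJ\ge\tilde m(\alpha^2+p^2).$$

Here $1\le1/j\le1.3$, $\ nj\ge1$ and $n/j\le2.275<t/a$. So (14) yields

$$n(j/r^2-1)\hat\Gamma+tas^2\hat\Gamma/r^2\ge nac\,\hat\Gamma/j .$$

Next, $d\le d_0+n\tilde m$. By (8), (17) and (20),

$$\mathcal R\le acdp^2/j+a^2s^2(0.07+0.351c+0.592c^2).$$

Using $p^2\le m\alpha^2$, we get

$$\frac{n\hat\Gamma-dp^2}j\ge\frac{\alpha^2(n\tilde m-d_0m)}j\ge0.73\,\alpha^2n\tilde m-1.3\,\alpha^2d_0 .$$

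By (17) and convexity in $z$,

$$\ell-(1+0.73\alpha^2)ac\tilde m\le\tfrac12S^2z^2-(1+0.73\alpha^2)acz\le2a^2c^2Y,$$

where

$$Y=1.124b^2-1.06\alpha-0.77\alpha^3+0.04 .$$

Here we used that $Y\ge7.11\alpha^2-1.06\alpha+0.04>0$, which follows from (16).

Finally, $\tilde m\dot p\le q(1-q)_+/(X-q)\le1/(3X)$. Altogether, for $c\ge0$,

$$-\Phi\le2na^2c^2Y+2.184\,\alpha^2a^2c+tas^2\Big(3.46\,\alpha ac+\frac2{3\lambda r^4}\Big)+a^2s^2(0.07+0.351c+0.592c^2). \tag{22}$$

**Averaging.** We have

$$\langle2nc^2\rangle_\pm=\frac12\pm\frac{4t}{3\pi},\qquad\langle c\rangle_+=\frac1\pi,\qquad\langle s^2c\rangle_+=\frac1{3\pi},\qquad\langle s^2c^2\rangle_\pm=\frac1{16},$$

$$\Big\langle\frac{s^2}{r^4}\Big\rangle_+\le\frac1{2(1-a^2)}-\frac1{4(1+a)^4}\le0.42,\qquad\frac{4t}3\Big(\frac12-\frac{4t}{3\pi}\Big)\le\frac\pi{16}.$$

With (19), (21) and (22), these give

$$-\frac{\langle\Phi\rangle}{a^2}\le\Big[\frac{Y+b^2}2+\frac{4t}{3\pi}(Y-b^2)+0.368\,\alpha t\Big]+\frac\pi{16}(Q^2-b^2)+0.0217Q^2+0.7\alpha^2+\frac{0.35}R+0.11 .$$

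By (16), the coefficient of $t$ in the bracket is at least $0.016-0.082\alpha+0.149\alpha^2>0$. So we may replace $t$ by $3/4$ there. The result is

$$-\frac{\langle\Phi\rangle}{a^2}\le0.906b^2+0.297\big(b+0.3(1-\alpha^2)\big)^2+0.278-0.59\alpha+0.7\alpha^2-0.63\alpha^3. \tag{23}$$

### Step 3. The interior term

**The region $r\le r_0$.** Since $r_0\le1+ta$, the mean in (10) is at most $\varphi(3\varrho/4)\le0.5+0.41\varrho^2$.

By Lemma 3(c), $-\dot p\le2(1-p)$, so $(1-p)/r^2$ is nonincreasing. Thus $\varrho^2\le(1-p)/(1-\mu)$ on $(0,r_*)$. By (12), this region contributes to $\mathcal I$ at most

$$\frac{t^2}\lambda\int_0^{r_0}(0.5+0.41\varrho^2)\,|p'|\,dr\le\frac{t^2}\lambda\big[0.705(1-\mu)+0.91(\alpha-\mu)\big].$$

Lemma 3(d) gives $1+2\mu\ge\sqrt{1+8\alpha^2}\ge(1+4\alpha)/\sqrt3$. Since $t^2/\lambda=25a^2/16$, the contribution is at most $a^2(1.635-1.49\alpha)$.

**The region $r\ge r_0$.** Here $\gamma:=-\cos\vartheta\ge0$ and $\dot p=1-p^2+|q|>0$. The bracket in $\mathcal I$ equals

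$$\frac{t\gamma\dot p}\lambda\Big[\frac{t\gamma}n\,m(1-p)+X|\tilde m|\Big(\frac{t\gamma}{n(1+p)}-\frac2r\Big)\Big].$$

We have $n\ge1/4$, $\ m\le1$ and $2/r\ge13/8$. By Step 1, $X|\tilde m|\le2X\xi p\le2.4\lambda ap=1.92Rtp$. Moreover,

$$p\Big(\frac3{1+p}-\frac{13}8\Big)\le0.4(1-p),$$

since this is equivalent to $9.8p^2-11p+3.2\ge0$. So the bracket in $\mathcal I$ is at most

$$\frac{t^2}\lambda(4\gamma^2+0.768R\gamma)(1-p)_+\,\dot p .$$

Along each ray, $\int(1-p)_+\dot p\,dr/r\le(1-\alpha)^2/2$. We integrate over the half circle $\gamma\ge0$ and add the first region. This gives

$$\mathcal I/a^2\le1.635-1.49\alpha+(0.782+0.192R)(1-\alpha)^2. \tag{24}$$

### Step 4. Conclusion

By (23) and (24), $\mathcal G-\mathcal I\ge a^2\Lambda$, where

$$\begin{aligned}\Lambda={}&R\,(1.058+0.384\alpha+1.058\alpha^2)-0.906b^2-0.297\big(b+0.3(1-\alpha^2)\big)^2\\&-2.695+3.644\alpha-1.482\alpha^2+0.63\alpha^3 .\end{aligned}$$

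Fix $\alpha\in(0,0.63]$. Since $\Lambda$ decreases in $b$, by (16) we may take $b=\min\{1.633,\ 1.027R\alpha\}$. The resulting function of $R$ is concave until $b$ reaches $1.633$, which happens at some $R\ge1.59/\alpha$. After that it is increasing. So it suffices to check two cases.

*Case $R=2.6$, $b=2.671\alpha$.* Expanding,

$$\Lambda\ge0.029+\alpha\,(4.166-7.261\alpha+1.089\alpha^2).$$

The quadratic is decreasing on $[0,0.63]$ and exceeds $0.02$ at $0.63$. So $\Lambda>0$.

*Case $R=1.59/\alpha$, $b=1.633$.* Expanding,

$$\Lambda\ge\frac{1.682}\alpha-5.611+5.326\alpha-1.138\alpha^2+0.613\alpha^3\ge\frac{1.682}\alpha+4.846\alpha-5.611 .$$

This is positive because $2\sqrt{1.682\cdot4.846}>5.7$.

Thus $a>0$ implies $\mathcal G>\mathcal I$, which contradicts Proposition 5. Hence $a=0$ and $u=U$. Together with Proposition 4, this proves Theorem 1. ∎

## 6. Proof of Theorem 2

For $N\ge7$ there is no need to locate a zero. Let $r=|x|$, let $f$ be the profile of $U$, and set $w=u/f$. Recall that $f'(0)>0$ and that $p=\dot f/f>0$ on $(0,1)$; see [6]. With $\Sigma=\mathbb S^{N-1}$,

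$$\ddot w+(N-2+2p)\dot w+\Delta_\Sigma w+(N-1)w+Xf^2(1-|w|^2)w=0 .$$

Define

$$H(r)=\int_\Sigma\Big[|\dot w|^2-|\nabla_\Sigma w|^2+(N-1)|w|^2-\tfrac12Xf^2(1-|w|^2)^2\Big].$$

Then $H(1)=\int_\Sigma|\dot w|^2\ge0$, and $r^{N-2}H=O(r^{N-4})$ as $r\to0$. The equation gives

$$\dot H=-\int_\Sigma\Big[2(N-2+2p)|\dot w|^2+(1+p)Xf^2(1-|w|^2)^2\Big].$$

Integrate $(r^{N-2}H)'$ over $(0,1)$ and drop the nonnegative potential terms. This yields

$$4\int_Bp|w_r|^2+(N-2)\int_B\Big[|\nabla w|^2-\frac{N-1}{r^2}|w|^2\Big]\le0 .$$

Let $\bar w(r)$ be the spherical mean of $w$, so that $\bar w\in H^1_0(B)$. By Poincaré's inequality on $\Sigma$, the second integral is at least $\int_B\big[|\nabla\bar w|^2-(N-1)|\bar w|^2/r^2\big]$. As in [7], this is nonnegative by Hardy's inequality, because $(N-2)^2/4\ge N-1$. Hence $w_r=0$, and $u=U$. ∎
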